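\documentclass[reqno, 12pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsthm, amsmath, amssymb, enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vep}{\varepsilon}
\newcommand{\lsm}{\lesssim}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\nms}[1]{\| #1 \|}
\newcommand{\av}[1]{\langle #1 \rangle}
\newcommand{\fl}[1]{\lfloor #1 \rfloor}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\gen}{\operatorname{gen}}
\newcommand{\lo}{\mathrm{lo}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{The exact order of the $l^2$ decoupling constant for the parabola}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the $l^2L^p$ decoupling constant of the parabola up to an absolute factor, uniformly in the scale $\delta$ and in $p\geq 2$.
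At $p=6$ it is comparable to $(\log\frac1\delta)^{1/6}$. This matches Bourgain's lower bound from 1993; the best previous upper bound was $O(\log\frac1\delta)$.
For $p<6$ it is comparable to $\min(\log\frac1\delta,\frac{1}{6-p})^{1/6}$.
The upper bounds hold for uniformly convex $C^2$ curves and depend only on the number of caps.
\end{abstract}
\maketitle

\section{Introduction}
Write $e(s)=e^{2\pi i s}$. Given an integrable $h$ on $[0,1]$ and an interval $J\subset[0,1]$, put
$$(\mc{E}_Jh)(x,t):=\int_J h(\xi)e(\xi x+\xi^2t)\,d\xi .$$
To a square $B\subset\R^2$ with center $c$ and side $R$ we attach the weight $w_B(X):=(1+|X-c|/R)^{-100}$.
Let $\delta=1/N$, where $N\geq2$ is an integer. As in \cite{li}, the decoupling constant $D_p(\delta)$ is the least number for which
$$\nms{\mc{E}_{[0,1]}h}_{L^p(B)}\leq D_p(\delta)\Big(\sum_{n=0}^{N-1}\nms{\mc{E}_{[n\delta,(n+1)\delta]}h}_{L^p(w_B)}^2\Big)^{1/2}$$
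holds for every $h$ and every axis-parallel square $B$ of side $\delta^{-2}$. Set
$$\Delta_p(N):=\Big(1+\min\Big(\log N,\frac1{|p-6|}\Big)\Big)^{1/6}N^{\max(0,\frac12-\frac3p)} .$$

\begin{thm}\label{main}
There is an absolute constant $C$ such that for all $2\leq p<\infty$ and all $\delta=1/N$,
$$C^{-1}\Delta_p(N)\leq D_p(\delta)\leq C\Delta_p(N).$$
In particular $D_6(\delta)\sim(\log\frac1\delta)^{1/6}$, and $\sup_\delta D_p(\delta)\sim(6-p)^{-1/6}$ for $2\leq p<6$.
\end{thm}

Let us recall what was known. Bourgain \cite{b93} proved that $D_6(\delta)\gtrsim(\log\frac1\delta)^{1/6}$, and Bourgain and Demeter \cite{bd} proved that $D_p(\delta)\lsm_\vep\delta^{-\vep}$ for $2\leq p\leq6$.
Li \cite{li} made this effective for $4<p<6$, with the bound $\exp(C(\log\frac1\delta)^{\frac34+\frac14\log_2\frac{p-2}2}\log\log\frac1\delta)$, and treated $p=6$ in \cite{li2}.
The high-low method of Guth, Maldague and Wang \cite{gmw} then gave $D_6(\delta)\lsm(\log\frac1\delta)^{C}$.

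For the exponential sums $\sum_{n\leq N}a_ne(nx+n^2t)$ one can work $p$-adically. In this way Guo, Li and Yung \cite{gly} obtained the $L^6$ bound $(\log N)^{2+\vep}$. The sharp bound $(\log N)^{1/6}$ for these sums is due to Deng, Fan, Guo, Guo and Luo \cite{dfggl} and, independently, to Li and Yung \cite{ly}. As noted in \cite{dfggl}, the argument there does not give the sharp bound for $D_6(\delta)$.

The best previous bounds for $D_p(\delta)$ are those of Du \cite{du}. He showed that $D_p(\delta)\lsm_p1$ for $p<6$ and $D_6(\delta)\lsm\log\frac1\delta$, by way of the weak type estimate
$$\Big\|\sum_\theta f_\theta\Big\|_{L^{6,\infty}}^6\lsm\Big(\sum_\theta\nms{f_\theta}_\infty^2\Big)^2\sum_\theta\nms{f_\theta}_2^2$$
for functions $f_\theta$ with Fourier support in the $\delta\times\delta^2$ caps $\theta$. This estimate is efficient when the wave packets of each $f_\theta$ have a common height. In general about $\log\frac1\delta$ heights matter, and adding them by the triangle inequality costs a factor $(\log\frac1\delta)^{5/6}$. Our task is to remove this factor completely.

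We prove the upper bound in a more general form. Let $\gamma\in C^2(\R)$ satisfy $1\leq\gamma''\leq3$, and for $n\in\Z$ let
$$\theta_n(c):=\{\zeta\in\R^2:|\zeta_1-n|\leq c,\ |\zeta_2-\gamma(\zeta_1)|\leq c\}.$$

\begin{thm}\label{main2}
Let $\mc{S}\subset\Z$ have at most $N$ elements, and for $n\in\mc{S}$ let $f_n$ be a Schwartz function with Fourier support in $\theta_n(10)$. Then for $2\leq p<\infty$,
\begin{equation}\label{dec}
\Big\|\sum_{n\in\mc{S}}f_n\Big\|_p\leq C\Delta_p(N)\Big(\sum_{n\in\mc{S}}\nms{f_n}_p^2\Big)^{1/2},
\end{equation}
where $C$ is absolute.
\end{thm}

Taking $\gamma(\xi)=N^2\Gamma(\xi/N)$ gives decoupling at scale $1/N$ for any curve $\Gamma$ with $1\leq\Gamma''\leq3$. This covers the circle, which was considered in the appendix to \cite{li}.

\subsection*{Organization of the paper}
Section \ref{basic} contains the Fourier analytic tools. In Section \ref{summing} they are combined into an estimate for a sum over frequency intervals of arbitrary lengths. Section \ref{tiles} applies this estimate twice to sums of wave packets. Section \ref{level} deals with the interaction between different heights, and Section \ref{stopping} proves the upper bounds. The lower bound is in the appendix.

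Several ingredients come from earlier work.
\begin{itemize}
\item Splitting a square function into high and low frequencies is the method of \cite{gmw}. Grouping caps without regard to the lengths of the groups, and then using that the squares of the groups oscillate in different sectors, is an idea of Cushman, Demeter and Wu \cite{cdw}.
\item Lemma \ref{bn} is a broad-narrow argument in the sense of \cite{bg}. Bilinear reductions without loss also appear in \cite{dfggl,du}, and \cite{dfggl} likewise applies Littlewood--Paley theory to $|f|^2$.
\item Our tiles correspond to the wave envelopes of \cite{gwz}. Selecting envelopes according to the amplitude is an idea of Guth and Maldague \cite{gm}.
\end{itemize}
The main new points are Proposition \ref{levelprop} and the stopping time argument that follows it. Roughly, wave packets whose local average height is stable over $\ell$ out of $\Lambda$ relevant scales obey the weak $L^6$ estimate with a loss of only $(\log\frac{2\Lambda}\ell)^{C}$. A given packet has stability $\ell$ for only $O(\ell)$ dyadic amplitudes, and the sum of $\ell(\log\frac{2\Lambda}\ell)^C$ over dyadic $\ell\leq\Lambda$ is $O(\Lambda)$.

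\subsection*{Notation}
Implied constants, and constants called $C$ or $c$, are absolute unless a dependence is indicated. Points of $\R^2$ are written $X=(x,t)$. The \emph{spectrum} of a function is the support of its Fourier transform. From now on an \emph{interval} $\tau$ is a finite nonempty set of consecutive integers, and $|\tau|$ is its cardinality. We put $\theta_n:=\theta_n(1/10)$, $\theta_\tau:=\bigcup_{n\in\tau}\theta_n$, and
$$[h]_\tau:=\sup_{(x,t)}\frac1{|\tau|}\int_x^{x+|\tau|}|h(x',t)|\,dx',\qquad \Phi_b(u):=\min(u^5,u^b)\quad(b\geq5).$$
Note that $\Phi_b(su)\leq s^5\Phi_b(u)$ for $s\leq1$ and $\Phi_b(su)\leq s^b\Phi_b(u)$ for $s\geq1$.

\section{Basic tools}\label{basic}
A \emph{system} is a finite family $\mc{P}$ of disjoint intervals together with Schwartz functions $f_\tau,g_\tau$ ($\tau\in\mc{P}$) such that $f_\tau$ has spectrum in $\theta_\tau$, $g_\tau$ has spectrum in $\theta_\tau-\theta_\tau$, and $|f_\tau|^2\leq g_\tau$. If $g_\tau$ is not specified, it is $|f_\tau|^2$. We write
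$$f:=\sum_\tau f_\tau,\qquad g:=\sum_\tau g_\tau,\qquad \mc{N}:=\sum_\tau|f_\tau|^2/g_\tau,$$
with $0/0=0$. Then $\mc{N}\leq\#\mc{P}$ and $(\sum_\tau|f_\tau|)^2\leq\mc{N}g$.

A \emph{run} is a nonempty set $I$ of consecutive members of $\mc{P}$, and $f_I:=\sum_{\tau\in I}f_\tau$. Disjoint runs $I,I'$ are \emph{transverse} if the distance between them, as subsets of $\Z$, is at least $1/9$ of the diameter of their union. In that case we set $\Br_{I,I'}:=\min(|f_I|,|f_{I'}|)$.

We will use two elementary facts. First, if an interval $\tau'$ contains all members of $I$, then
\begin{equation}\label{line}
[|f_I|^2]_{\tau'}\lsm\Big[\sum_{\tau\in I}|f_\tau|^2\Big]_{\tau'}\lsm\sum_{\tau\in I}[|f_\tau|^2]_\tau .
\end{equation}
Indeed, let $\eta$ be Schwartz with $|\eta|\geq1$ on $[0,1]$ and spectrum in $[-\frac1{100},\frac1{100}]$. For fixed $t$ and $x_0$ the functions $f_\tau(x,t)\eta((x-x_0)/|\tau'|)$ are orthogonal in $L^2(dx)$.

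Second, let $\Phi(u)=\min(u^a,u^b)$ with $1\leq a\leq b$. If a linear operator $U$, possibly acting on vector valued functions, satisfies $\nms{Uh}_q^q\leq M\nms{h}_q^q$ for $q=a,b$, then
\begin{equation}\label{split}
\int\Phi(|Uh|)\lsm_bM\int\Phi(|h|).
\end{equation}
This follows on writing $h=h1_{|h|>1}+h1_{|h|\leq1}$.

\subsection{Sectors}
For an interval $\tau$ let $a_\tau:=\gamma'(\min\tau-\frac12)$, $b_\tau:=\gamma'(\max\tau+\frac12)$, and
$$\Sigma_\tau:=\{\zeta:|\zeta_2-s\zeta_1|\leq1\text{ for some }s\in[a_\tau,b_\tau]\}.$$
By the mean value theorem $\theta_\tau-\theta_\tau\subset\Sigma_\tau$. Fix a smooth real even $\phi$ that equals $1$ on $[-1,1]$ and is supported in $[-\frac32,\frac32]$. Given a function $h_\tau$, let $h_\tau^{\lo}$ be its image under the Fourier multiplier $\phi(|\tau|\zeta_1)$. Then $|h_\tau^{\lo}|\lsm[h_\tau]_\tau$.

\begin{lemma}\label{sector}
Let $\tau$ range over at most $K$ disjoint intervals, and let $h_\tau\in L^1\cap L^\infty$ be real with spectrum in $\Sigma_\tau$. Put $R:=\sum_\tau(h_\tau-h_\tau^{\lo})$. Then for $b\geq5$,
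$$\int\Phi_b\big((|R|/K)^{1/2}\big)\lsm_bK^{-2}\sum_\tau\int\Phi_b(|h_\tau|^{1/2}).$$
In particular $\nms{R}_{5/2}^{5/2}\lsm K^{1/2}\sum_\tau\nms{h_\tau}_{5/2}^{5/2}$.
\end{lemma}
\begin{proof}
Let $\Pi_\tau$ be the operator with symbol
$$(1_{\zeta_2\geq a_\tau\zeta_1-1}-1_{\zeta_2>b_\tau\zeta_1+1})(1-\phi(|\tau|\zeta_1)).$$
Where this is nonzero, $\zeta_2/\zeta_1$ lies within $1/|\zeta_1|$ of $[a_\tau,b_\tau]$, and $b_\tau-a_\tau\geq|\tau|\geq1/|\zeta_1|$. Since the $[a_\tau,b_\tau]$ have disjoint interiors, the symbols have bounded overlap. So $h\mapsto(\Pi_\tau h)_\tau$ has norm $O(1)$ on $L^2$, where we use counting measure in $\tau$.

Half-plane projections are uniformly of weak type $(1,1)$, and the second factor of the symbol is uniformly bounded on $L^1$. Hence the same map has weak $(1,1)$ norm $O(K)$. Marcinkiewicz interpolation and duality give
$$\Big\|\sum_\tau\Pi_\tau u_\tau\Big\|_q^q\lsm_qK^{q-2}\sum_\tau\nms{u_\tau}_q^q\qquad(2<q<\infty)$$
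for arbitrary $u_\tau$. Finally $R=2\operatorname{Re}\Pi_+\sum_\tau\Pi_\tau h_\tau$, where $\Pi_+$ is the projection to $\zeta_1>0$. Now apply \eqref{split} with exponents $5/2$ and $b/2$.
\end{proof}

\subsection{A local bilinear estimate}
Let $I,I'$ be transverse. Let $d\geq1$ be the diameter of their union and $n_0$ its least element. The \emph{cells} are the squares of the unit grid in the coordinates $(x+\gamma'(n_0)t,\,d\cdot t)$.

\begin{lemma}\label{local}
Let $I,I'$ be transverse runs in a system.
\begin{enumerate}[$(a)$]
\item There is a probability density $w$ such that $\int_\Omega\Br_{I,I'}^4\lsm\int_\Omega(g\ast w)^2$ for every union of cells $\Omega$.
\item For $\lambda,M>0$,
$$\lambda^4|\{\Br_{I,I'}>\lambda,\ \mc{N}\leq M\}|\lsm\int_{g>c\lambda^2/M}g^2 .$$
\end{enumerate}
\end{lemma}
\begin{proof}
We work in the coordinates above. After a modulation, the spectra of $f_I$ and $f_{I'}$ lie within $1/d$ of two arcs of a graph. The slopes of these arcs are $O(1)$, and any slope of one differs from any slope of the other by $\gtrsim1$. The spectrum of $g_\tau$ lies in $B(0,C|\tau|)$ for $\tau\in I\cup I'$. Let $w_\rho$ be the probability density proportional to $(1+|X|/\rho)^{-10}$.

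Consider a disc $B=B(X,\rho)$ with $\rho\leq d$. Call $\tau\in I\cup I'$ \emph{long} if $|\tau|\geq1/\rho$ and \emph{short} otherwise. Let $u,u'$ be the sums of the $f_\tau$ over the long members of $I,I'$. Take a Schwartz cutoff $\eta_B$ adapted to $B$, with $|\eta_B|\geq1$ on $5B$ and spectrum in $B(0,1/\rho)$. The spectra $A,A'$ of $u\eta_B,u'\eta_B$ lie within $O(1/\rho)$ of the two arcs, so $|A\cap(\zeta-A')|\lsm\rho^{-2}$ for every $\zeta$. By Plancherel and Cauchy--Schwarz,
$$\nms{uu'\eta_B^2}_2^2\lsm\rho^{-2}\nms{u\eta_B}_2^2\nms{u'\eta_B}_2^2 .$$
For long $\tau$ the spectra of $f_\tau\eta_B$ have bounded overlap. Hence
\begin{equation}\label{long}
\int_{5B}|uu'|^2\lsm|B|\,(g\ast w_\rho)(X)^2 .
\end{equation}
All intervals are long when $\rho\geq1$, so the case $\rho=1$ gives $(a)$.

For short $\tau$ we have $g_\tau\lsm(g_\tau\ast w_\rho)(X)$ on $5B$, because $g_\tau\geq0$ has spectrum in $B(0,C/\rho)$. Thus
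\begin{equation}\label{short}
\sum_{\tau\text{ short}}|f_\tau|\lsm\big(M(g\ast w_\rho)(X)\big)^{1/2}\quad\text{on }5B\cap\{\mc{N}\leq M\}.
\end{equation}
Let $E$ be the set in $(b)$ and let $s=c_1\lambda^2/M$ with $c_1$ small. If $X\in E$ then $g(X)\geq\lambda^2/M$. So there is a largest $\rho\in\{d,d/2,d/4,\dots\}$ with $(g\ast w_\rho)(X)>s$. Put $B=B(X,\rho)$. If $\rho=d$ there are no short intervals. Otherwise $(g\ast w_\rho)(X)\leq4(g\ast w_{2\rho})(X)\leq4s$, and the sum in \eqref{short} is at most $\lambda/2$. In both cases $|uu'|\geq\lambda^2/4$ on $E\cap5B$.

The Hardy--Littlewood maximal function satisfies $\mc{M}g\gtrsim(g\ast w_\rho)(X)>s$ on $B$. So \eqref{long} gives $\lambda^4|E\cap5B|\lsm\int_B(\mc{M}g)^2$. By the Vitali covering lemma and the maximal theorem,
$$\lambda^4|E|\lsm\int_{\mc{M}g>cs}(\mc{M}g)^2\lsm\int_{g>cs/2}g^2 .$$
This proves $(b)$.
\end{proof}

\subsection{Bilinearization}
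\begin{lemma}\label{bn}
Let $\Phi(u)=\min(u^a,u^b)$ with $4\leq a\leq b\leq 100$, and let $A\geq2$ be an integer. Give the intervals of a system positive weights $\nu_\tau$ with sum $1$, and write $\nu_I=\sum_{\tau\in I}\nu_\tau$. Then there is a family $\mc{I}$ of disjoint runs with $\nu_I\leq1/A$ such that for every measurable $E$,
$$\int_E\Phi(|f|)\lsm\sum_{I\in\mc{I}}\nu_I\int\Phi(\nu_I^{-1/3}|f_I|)+A^C\int\Phi(g^{1/2})+A^C\max_{I,I'\text{ transverse}}\int_E\Phi(\Br_{I,I'}).$$
\end{lemma}
\begin{proof}
By the Marcinkiewicz multiplier theorem \cite[Chapter IV]{stein}, Khintchine's inequality and duality, we have
\begin{equation}\label{lp}
\Big\|\sum_k\chi_k(D)h_k\Big\|_q\lsm\Big\|\Big(\sum_k|h_k|^2\Big)^{1/2}\Big\|_q\qquad(2\leq q\leq100)
\end{equation}
in each of the following cases, uniformly in $\xi,v\in\R$.
\begin{enumerate}[(i)]
\item The $\chi_k(\zeta)$ are indicator functions in $\zeta_1$ of disjoint real intervals, of which $O(1)$ meet each set $\xi\pm[2^j,2^{j+1}]$.
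\item $\chi_k(\zeta)=\chi(\pm2^{-k}(\zeta_2/\zeta_1-v))$ for a fixed $\chi\in C_c^\infty(0,\infty)$.
\end{enumerate}

Going from left to right, choose a point from each $\tau$ at which the cumulative weight reaches or passes a new multiple of $1/A$. Add one point on either side of $\bigcup\mc{P}$. This gives a set $Z$ of at most $A+2$ integers. The members of $\mc{P}$ lying in any one gap of $Z$ have total weight at most $1/A$.

Assign each integer in a gap to its nearest point $\xi\in Z$, breaking ties to the left. This cuts the gaps into $O(A)$ \emph{half-gaps}. Cut each half-gap into the intervals $W$ on which $2^k\leq|n-\xi|<2^{k+1}$, $k\geq0$. Let $\mc{I}$ consist of the nonempty sets $\{\tau\in\mc{P}:\tau\subset W\}$. We divide $f$ into three parts.

\emph{Intervals in no member of $\mc{I}$.} All but $O(A)$ of these lie in a half-gap and contain one of its points $\xi\pm2^k$. Case (i) applies to those in a given half-gap. By \eqref{split}, the total contribution is at most $A^C\int\Phi(g^{1/2})$.

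\emph{Runs with $\nu_I\leq A^{-12}$.} Consider those in one half-gap. By (i) and \eqref{split},
$$\int\Phi\Big(A\Big|\sum_If_I\Big|\Big)\lsm\int\Phi\Big(A\Big(\sum_I|f_I|^2\Big)^{1/2}\Big).$$
Let $R_I=|f_I|^2-\sum_{\tau\in I}|f_\tau|^2$. On its spectrum $|\zeta_1|\geq4/5$. By the mean value theorem we also have $\pm(\zeta_2/\zeta_1-\gamma'(\xi))\in[2^{k-1},2^{k+3}]$ there, where $k$ is the index of $I$. By (ii) and \eqref{split} with exponents $a/2,b/2$, the last integral is
$$\lsm\int\Phi(Ag^{1/2})+\int\Phi\Big(A\Big(\sum_I|R_I|^2\Big)^{1/4}\Big)\lsm\int\Phi(Ag^{1/2})+\int\Phi\Big(A\Big(\sum_I|f_I|^4\Big)^{1/4}\Big).$$
As $a\geq4$, the function $\Phi(u^{1/4})$ is comparable to a convex function vanishing at $0$. By Jensen's inequality the last integrand is
$$\lsm\sum_I\nu_I\Phi(A\nu_I^{-1/4}|f_I|)\leq\sum_I\nu_I\Phi(\nu_I^{-1/3}|f_I|).$$
We add up the $O(A)$ half-gaps using $\Phi(\sum_iu_i)\lsm\sum_i\Phi(Au_i)$.

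\emph{Runs with $\nu_I>A^{-12}$.} There are at most $A^{12}$ of these. If $W,W'$ have indices $k,k'$ and distance at least $\frac14\max(2^k,2^{k'})$, then their runs are transverse. Otherwise they lie in the same gap and $|k-k'|\leq1$. So each run is transverse to all but at most six members of $\mc{I}$. Comparing with the largest $|f_I|$ at each point gives
$$\Big|\sum_If_I\Big|\leq6\max_I|f_I|+A^{12}\max_{I,I'\text{ transverse}}\Br_{I,I'},$$
where at most $A^{24}$ pairs occur. Since $\Phi(|f_I|)\leq\nu_I\Phi(\nu_I^{-1/3}|f_I|)$, the lemma follows.
\end{proof}

Fix $0<c_0\leq1/10$ and $N$. Consider systems of at most $N$ singletons $\{n\}$ in which $f_n$ has spectrum in $\theta_n(c_0)$ and $\sum_n\nms{f_n}_p^2\leq1$. Let $\mathbf{D}_p$ be the supremum of $\nms{f}_p$ over these systems, and let $\mathbf{B}_p$ be the supremum of $\nms{\Br_{I,I'}}_p$. Both are at most $N^{1/2}$.

\begin{cor}\label{bilin}
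For $5\leq p\leq7$ we have $\mathbf{D}_p\lsm1+\mathbf{B}_p$.
\end{cor}
\begin{proof}
Discard the zero functions, normalize $\nu_n=\nms{f_n}_p^2$ to have sum $1$, and take $\Phi(u)=u^p$. Then $\nms{g^{1/2}}_p\leq1$ and $\nms{f_I}_p\leq\mathbf{D}_p\nu_I^{1/2}$. Lemma \ref{bn} gives $\mathbf{D}_p^p\lsm A^{-p/6}\mathbf{D}_p^p+A^C(1+\mathbf{B}_p^p)$. Take $A$ to be a large constant.
\end{proof}

\subsection{$l^2L^5$ decoupling}
For the parabola, the next lemma is a case of \cite[Theorem 1.1]{du}. The tools above give a short proof.

\begin{lemma}\label{l5}
If finitely many Schwartz functions $f_n$ have spectrum in $\theta_n$, then $\nms{\sum_nf_n}_5\lsm(\sum_n\nms{f_n}_5^2)^{1/2}$.
\end{lemma}
\begin{proof}
We estimate $\mathbf{B}_5$, with $c_0=1/10$. Let $\nu_n=\nms{f_n}_5^2$ and $K\geq1$. Regroup two transverse runs into $O(K)$ intervals $\tau$, each of which is a singleton or has weight $\nu_\tau\leq1/K$. Integrating Lemma \ref{local}$(b)$ in $\lambda$, with $M=CK$, gives $\nms{\Br_{I,I'}}_5^5\lsm K^{1/2}\nms{g}_{5/2}^{5/2}$, where $g=\sum_\tau|f_\tau|^2$.

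If $|\tau|\geq2$, the multiplier $\phi(|\tau|\zeta_1)$ annihilates $f_n\overline{f_{n'}}$ for $n\neq n'$, so $\nms{g_\tau^{\lo}}_{5/2}\lsm\nu_\tau$. Applying Lemma \ref{sector} to these intervals, and the triangle inequality to the singletons, we get
$$\nms{g}_{5/2}^{5/2}\lsm1+K^{1/2}\sum_{|\tau|\geq2}\mathbf{D}_5^5\nu_\tau^{5/2}\leq1+K^{-1}\mathbf{D}_5^5 .$$
By Corollary \ref{bilin}, $\mathbf{D}_5^5\lsm K^{1/2}+K^{-1/2}\mathbf{D}_5^5$. Take $K$ to be a large constant.
\end{proof}

\section{Summing over intervals of unequal length}\label{summing}
\begin{prop}\label{sum}
Let $b\in\{5,14\}$ and let $K\geq1$ be an integer. Suppose that a system has at most $K$ intervals and that $[g_\tau]_\tau\lsm1$ for all $\tau$. Then for $\vep>0$,
$$\int_{\mc{N}\leq\vep K}\Phi_{b+9}(|f|/K)\lsm\vep^cK^{-4}\sum_\tau\int\Phi_b(g_\tau^{1/2}).$$
For $\vep=1$ the integral on the left is over all of $\R^2$.
\end{prop}
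\begin{proof}
We may assume that $\vep\leq1$, that $[g_\tau]_\tau\leq1$, and, after adding zero functions, that there are exactly $K$ intervals. Write $\Phi=\Phi_{b+9}$, $E=\{\mc{N}\leq\vep K\}$, $m_\tau=\int\Phi_b(g_\tau^{1/2})$ and $m=\sum_\tau m_\tau$. Let $R=g-\sum_\tau g_\tau^{\lo}$ and $v=(|R|/K)^{1/2}$. By Lemma \ref{sector},
\begin{equation}\label{highlow}
|g-R|\lsm K,\qquad\int\Phi_b(v)\lsm K^{-2}m .
\end{equation}

\emph{Step 1: the square function.} Since $|g_\tau^{\lo}|\lsm1$, \eqref{split} gives $\int|g_\tau^{\lo}|^7\lsm m_\tau$. We have $\Phi(u)\leq u^{14}$ and $\Phi\leq\Phi_b$. So by H\"older's inequality,
\begin{equation}\label{sq}
\int\Phi(g^{1/2}/K)\lsm K^{-8}\sum_\tau\int|g_\tau^{\lo}|^7+K^{-5/2}\int\Phi_b(v)\lsm K^{-9/2}m .
\end{equation}
On $E$ we have $|f|^2\leq\vep Kg$. Hence \eqref{sq} proves the proposition when $\vep\leq1/K$, with $c=1/2$. From now on let $\vep\geq1/K$.

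\emph{Step 2: the bilinear term.} We claim that for transverse runs $I,I'$,
\begin{equation}\label{bilsum}
\int_E\Phi(\Br_{I,I'}/K)=\int_0^\infty\Phi'(u)|E_u|\,du\lsm\vep^{1/2}K^{-4}m,
\end{equation}
where $E_u=E\cap\{\Br_{I,I'}>uK\}$.

First let $u\geq C_1\vep^{1/2}$ with $C_1$ large. Where $g>cu^2K/\vep$, \eqref{highlow} gives $g\leq2|R|$ and $v\geq1$. So Lemma \ref{local}$(b)$ yields
$$u^4|E_u|\lsm K^{-2}\int_{v\geq\max(1,\,cu\vep^{-1/2})}v^4 .$$
As $\Phi'(u)\lsm u^4$, these $u$ contribute $\lsm\vep^{1/2}K^{-2}\int_{v\geq1}v^5\lsm\vep^{1/2}K^{-4}m$.

As $\Phi'(u)\lsm u^{b+8}$, for the remaining $u$ it is enough to show that
\begin{equation}\label{smallu}
|E_u|\lsm u^{-b-8}K^{-4}m\qquad(0<u\leq C_1).
\end{equation}
Let $n=\lceil C_2u^{-2}\rceil$ with $C_2$ large. At each point of $E_u$ some $|f_\tau|$ exceeds $u$, so $|E_u|\lsm u^{-b}m$. This gives \eqref{smallu} if $n>K$.

If $n\leq K$, merge the members of $I$, and those of $I'$, into at most $K'=3K/n$ groups of at most $n$ consecutive intervals. The convex hulls $\tau'$ of the groups form a new system, with $g'=\sum_{\tau'}|f_{\tau'}|^2$. Define $R'$ from $g'$ as above. By \eqref{line}, $|g'-R'|\lsm K$. Apply Lemma \ref{local}$(b)$ with $M=K'$. Its threshold is at least $cC_2K/3$, and above this threshold $K\leq g'/2\leq|R'|$. Applying Lemma \ref{sector} to the functions $|f_{\tau'}|^2/n$, we get
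\begin{align*}
(uK)^4|E_u|&\lsm K^2\int\Phi_b\big((|R'|/K)^{1/2}\big)\\
&\lsm n^2\sum_{\tau'}\int\Phi_b(n^{-1/2}|f_{\tau'}|)\leq n^{2+b/2}m .
\end{align*}
The last step uses $|f_{\tau'}|\leq n\max_{\tau\subset\tau'}g_\tau^{1/2}$. This proves \eqref{smallu} and hence \eqref{bilsum}.

\emph{Step 3: the linear estimate.} Let $\mathbf{C}$ be the best constant in the case $\vep=1$ of the proposition, over all normalized systems as above with $K\leq K_0$ intervals. Trivially $\mathbf{C}\leq K_0^4$. Apply Lemma \ref{bn} to $f/K$ with $\nu_\tau=1/K$. A run $I$ has $\nu_IK$ members, so
$$\nu_I\int\Phi\Big(\frac{\nu_I^{-1/3}|f_I|}K\Big)\leq\nu_I^{13/3}\int\Phi\Big(\frac{|f_I|}{\nu_IK}\Big)\leq\mathbf{C}\nu_I^{1/3}K^{-4}\sum_{\tau\in I}m_\tau .$$
Together with \eqref{sq} and \eqref{bilsum}, this gives
$$\int_E\Phi(|f|/K)\lsm(A^{-1/3}\mathbf{C}+A^C\vep^{1/2})K^{-4}m .$$
Taking $\vep=1$ and $A$ a large constant shows that $\mathbf{C}\lsm1$, uniformly in $K_0$. For general $\vep$ we then take $A=\lceil2\vep^{-1/(4C)}\rceil$.
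\end{proof}

\section{Tiles and wave packets}\label{tiles}
\subsection{Tiles}
Let $\mc{S}\subset\Z$ be finite. Fix a rooted binary tree whose leaves, from left to right, are the elements of $\mc{S}$, and whose other nodes have exactly two children. We identify a node with the smallest interval containing its leaves. The nodes of depth $k$ are then at most $2^k$ disjoint intervals. Put $\nu_n:=2^{-\operatorname{depth}(n)}$. The leaves under a node of depth $k$ have total weight $2^{-k}$.

Give $\mc{S}\times\Z$ the measure $\mu$ with $\mu\{(n,y)\}=\nu_n$. Norms and averages $\av{\cdot}_P$ on this space refer to $\mu$. A \emph{tile} of generation $\gen P=k$ is a set $P=(\tau\cap\mc{S})\times Y$, where $\tau$ is a node of depth $k$ and $Y\subset\Z$ is a dyadic interval with $|\tau|\leq|Y|<2|\tau|$. Thus $\mu(P)=2^{-k}|Y|$. Any two tiles are nested or disjoint. Each point $z=(n,y)$ is itself a tile, of generation $\operatorname{depth}(n)$. We say that a tile, or a function, \emph{lies over} $\tau$ if it is contained, or supported, in $\tau\times\Z$.

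To the tile $P$ we attach the polynomial
$$\pi_P(x,t):=1+t^2+|Y|^{-2}\big(x+\gamma'(\min\tau)t-\min Y\big)^2 .$$
Since $\gamma'$ varies by at most $3|\tau|$ on $\tau$, we have $\pi_Q\lsm\pi_P$ whenever $P\subset Q$. Also
\begin{equation}\label{pi}
\sum_{P\text{ with node }\tau}\pi_P^{-1}\lsm1,\qquad\int_\R\pi_P^{-1}\,dx\lsm|Y|,\qquad\int_{\R^2}\pi_P^{-2}\lsm|Y| .
\end{equation}

\begin{lemma}\label{count}
Let $P$ range over finitely many tiles of generation at least $j$, whose nodes are pairwise equal or disjoint. Given $c_P\geq0$, put
$$H:=\sum_Pc_P1_P,\qquad V:=\sum_Pc_P2^{-\gen P}\pi_P^{-2}.$$
Suppose that $\av{H}_Q\leq r$ for every tile $Q$ of generation $j$.
\begin{enumerate}[$(a)$]
\item If $\tau$ is a node of depth $j$ and $V_\tau$ is the part of $V$ coming from tiles over $\tau$, then $[V_\tau]_\tau\lsm2^{-j}r$.
\item We have $V\leq Cr+|R|$, where $\nms{R}_{5/2}^{5/2}\lsm2^{-j}\nms{H}_{5/2}^{5/2}$.
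\end{enumerate}
\end{lemma}
\begin{proof}
For $P\subset Q$ we have $\pi_P^{-2}\lsm\pi_P^{-1}\pi_Q^{-1}$. Summing over the tiles $Q$ with node $\tau$ and using \eqref{pi},
$$\int_x^{x+|\tau|}V_\tau(x',t)\,dx'\lsm\sum_Q\pi_Q(x,t)^{-1}\sum_{P\subset Q}c_P\mu(P)\lsm2^{-j}r|\tau| .$$
This is $(a)$.

Convolving $(1+|X|^2)^{-2}$ with a nonnegative Schwartz function of small spectrum gives a comparable function with spectrum in the unit disc. After an affine change of variables, we can therefore replace each $\pi_P^{-2}$ by a comparable function, in such a way that $V_\tau$ acquires spectrum in $\Sigma_\tau$. By $(a)$, $\sum_\tau|V_\tau^{\lo}|\lsm r$.

The hypothesis on the nodes gives $\sum_{P\text{ over }\tau}2^{-\gen P}\pi_P^{-2}\lsm2^{-j}$. So H\"older's inequality and \eqref{pi} give $\sum_\tau\nms{V_\tau}_{5/2}^{5/2}\lsm2^{-3j/2}\nms{H}_{5/2}^{5/2}$. Now $(b)$ follows from Lemma \ref{sector} with $K=2^j$.
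\end{proof}

\subsection{Wave packets}
A \emph{packet family} consists of Schwartz functions $\varphi_z$, $z=(n,y)$, with spectrum in $\theta_n$ and $|\varphi_z|\leq\pi_z^{-4}$. If we only ask that $|\varphi_z|\lsm\pi_z^{-2}$, we call the family \emph{weak}. For finitely supported $F$ on $\mc{S}\times\Z$ let
$$TF:=\sum_{z=(n,y)}\nu_n^{1/2}F(z)\varphi_z .$$
For a weak family, Cauchy--Schwarz and \eqref{pi} give
\begin{equation}\label{sqfn}
\sum_n|T(F1_{\{n\}\times\Z})|^2\lsm\sum_z\nu_n|F(z)|^2\pi_z^{-2}.
\end{equation}
Similarly, H\"older's inequality gives $\nms{T(F1_{\{n\}\times\Z})}_5^5\lsm\nu_n^{5/2}\sum_y|F(n,y)|^5$. Consequently, if $F$ lies over a node $\tau$ of depth $j$, then
\begin{equation}\label{Tbounds}
\nms{TF}_5^5\lsm2^{-3j/2}\nms{F}_5^5,\qquad[|TF|^2]_\tau\lsm2^{-j}\max_{\gen Q=j}\av{|F|^2}_Q .
\end{equation}
The first bound follows from Lemma \ref{l5} and H\"older's inequality in $n$. The second follows from \eqref{line}, \eqref{sqfn} and Lemma \ref{count}$(a)$.

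For $k\geq1$ we say that $F$ has \emph{class $k$} if it is supported on points of generation at least $k$ and
\begin{equation}\label{class}
\av{|F|^5}_Q^{2/5}\leq2^{-k}
\end{equation}
for every tile $Q$ of generation $k-1$. Then \eqref{class} also holds for all tiles of earlier generations. Any restriction of $F$ again has class $k$.

\begin{lemma}\label{oneclass}
Let $F$ have class $k$ and lie over a node of depth $j\leq k$. Then, for a weak packet family,
$$\int\Phi_{14}(2^j|TF|)\lsm2^{4j}2^{-k/2}\nms{F}_5^5 .$$
\end{lemma}
\begin{proof}
For $j=k$ this follows from the first bound in \eqref{Tbounds}. Let $j<k$. The given node contains at most $K=2^{k-1-j}$ nodes $\tau$ of depth $k-1$. Put $f_\tau=2^kT(F1_{\tau\times\Z})$. By \eqref{Tbounds}, $[|f_\tau|^2]_\tau\lsm1$ and $\sum_\tau\nms{f_\tau}_5^5\lsm2^{7k/2}\nms{F}_5^5$. Apply Proposition \ref{sum} with $b=5$ and $\vep=1$.
\end{proof}

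A second use of Proposition \ref{sum} lets us add any number of classes without loss, provided that a single generation of tiles separates them.

\begin{lemma}\label{manyclass}
Let $j\geq0$ and $F=\sum_{k\geq\max(j,1)}F_k$, where $F_k$ has class $k$. Suppose that $F$ is supported on a finite family $\mc{A}$ of tiles of generation $j$, each of which meets the support of at most one $F_k$. Put
$$V_{\mc{A}}:=2^{-j}\sum_{P\in\mc{A}}\pi_P^{-2},\qquad m:=\sum_k2^{-k/2}\nms{F_k}_5^5 .$$
Then, for a packet family, $0<\alpha\leq1$ and $\vep>0$,
$$|\{|TF|>\alpha\}|\lsm\alpha^{-23}m,\qquad|\{|TF|>\alpha,\ V_{\mc{A}}\leq\vep\}|\lsm\vep^c\alpha^{-23}m .$$
\end{lemma}
\begin{proof}
Let $j'=\max(j-1,0)$ and $K=2^{j'}$. For each node $\tau$ of depth $j'$ put
$$f_\tau=2^j\sum_PT(F1_P),\qquad g_\tau=C4^j\sum_P|\pi_PT(F1_P)|^2,$$
where the sums run over the $P\in\mc{A}$ lying over $\tau$. Multiplication by a polynomial does not enlarge the spectrum. Also $\sum_P\pi_P^{-2}\lsm1$, because $\tau$ contains at most two nodes of depth $j$. By Cauchy--Schwarz these functions form a system if $C$ is large, and $\mc{N}\leq2KV_{\mc{A}}$.

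The sum defining $g_\tau$ is the average of $|\sum_P\pm\pi_PT(F1_P)|^2$ over all choices of signs. The functions $\pm\pi_P\varphi_z$, $z\in P$, form a weak packet family. On tiles $Q$ of generation $j'$ we have $\av{|F|^2}_Q\leq\sum_{k\geq j}2^{-k}\lsm2^{-j}$. So \eqref{Tbounds} gives $[g_\tau]_\tau\lsm1$.

Next, $g_\tau^{1/2}\lsm\max_P2^j|\pi_P^2T(F1_P)|$. The functions $\pi_P^2\varphi_z$, $z\in P$, also form a weak packet family, and $F1_P$ has a single class. By Lemma \ref{oneclass}, $\sum_\tau\int\Phi_{14}(g_\tau^{1/2})\lsm2^{4j}m$. Both claims now follow from Proposition \ref{sum} with $b=14$ and Chebyshev's inequality.
\end{proof}

\section{The level set estimate}\label{level}
Suppose now that $\mc{S}=\mc{S}_1\cup\mc{S}_2$ is the union of two transverse runs of singletons. Fix a tree and a packet family, and set
$$T_\iota F:=T(F1_{\mc{S}_\iota\times\Z}),\qquad\Br F:=\min_{\iota=1,2}|T_\iota F|,\qquad T_{\max}F:=\max_{\iota=1,2}|T_\iota F| .$$
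Lemma \ref{manyclass} holds with $T_{\max}F$ in place of $|TF|$, and
\begin{equation}\label{tri}
\Br F\leq\Br G+T_{\max}(F-G).
\end{equation}
Every $\pi_P$ varies by at most a bounded factor on each of the cells associated with $\mc{S}_1,\mc{S}_2$.

Fix a power of two $\Lambda\geq1$ and an integer $i_0\geq0$. The sets $[i\Lambda,(i+1)\Lambda)$ are called \emph{windows}. For $k$ in the $i$th window we put $\beta_k:=1+|i-i_0|$. The letter $\ell$ ranges over the powers of two in $[1,\Lambda]$, and
$$\sigma_\ell:=\log_2(2\Lambda/\ell),\qquad\fl{k}_\ell:=\ell\fl{k/\ell}.$$

\begin{prop}\label{levelprop}
Let $F=\sum_{k\geq1}\sum_\ell F_{k,\ell}$ be a finite sum of functions with disjoint supports. Assume that
\begin{enumerate}[$(a)$]
\item $F_k:=\sum_\ell F_{k,\ell}$ has class $k$;
\item $F_{k,\ell}$ is supported in a finite union $A_{k,\ell}$ of tiles of generation $\fl{k}_\ell$;
\item $A_{k,\ell}\cap A_{k',\ell}=\emptyset$ whenever $k\neq k'$ and $\fl{k}_\ell=\fl{k'}_\ell$.
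\end{enumerate}
Put $m_{k,\ell}:=2^{-3k}\mu(A_{k,\ell})+2^{-k/2}\nms{F_{k,\ell}}_5^5$. Then
\begin{equation}\label{leveleq}
|\{\Br F>C\}|\lsm\sum_{k,\ell}(\beta_k\sigma_\ell)^{140}m_{k,\ell}.
\end{equation}
\end{prop}

The idea is as follows. We enlarge each tile of $A_{k,\ell}$ for as long as the enlarged tile nearly determines $k$, so that Lemma \ref{manyclass} applies to long blocks of classes. When this ceases to be possible the tiles are sparse. Their wave packets then matter only on a small set, and on that set Lemma \ref{local}$(a)$ disposes of all much larger classes. Thus only a few blocks matter at any one point.

\begin{proof}
An \emph{atom} is a triple $(P,k,\ell)$, where $P\subset A_{k,\ell}$ is a tile of generation $\fl{k}_\ell$. Its function is $F_{k,\ell}1_P$ and its mass is $2^{-3k}\mu(P)+2^{-k/2}\nms{F_{k,\ell}1_P}_5^5$. For a set $\mf{a}$ of atoms, let $F_{\mf{a}}$ and $m(\mf{a})$ be the sums of their functions and of their masses.

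\emph{Step 1: blocks and pieces.} In Steps 1--3 we fix $\ell$ and a window, and consider only atoms with this $\ell$ and with $k$ in this window. Let $m_*$ be their total mass. Write $\sigma=\sigma_\ell$, $\beta=\beta_k$ and $\vep=2^{-C_0\sigma}$, where $C_0$ is a large absolute integer. Put
$$W:=\sum_{k\text{ in the window}}2^{-3k}1_{A_{k,\ell}},\qquad\text{so that}\quad\int W\,d\mu\leq m_* .$$
The \emph{range} of an atom $(P,k,\ell)$ is the largest power of two $L\in[\ell,\Lambda]$ such that
\begin{equation}\label{range}
2^{-3k}\leq\vep^{-1}\av{W}_Q,\qquad\text{where }Q\supset P\text{ is the tile of generation }\fl{k}_L .
\end{equation}
It exists because \eqref{range} holds for $L=\ell$. There are $\sigma$ possible ranges.

A \emph{block} is the set of atoms with given range $L$ and given value $a=\fl{k}_L$. A \emph{piece} is the set of atoms with given range $L<\Lambda$ and given value $j=\fl{k}_\ell$. Each block with $L<\Lambda$ is a union of pieces. There are at most $\sigma2^\sigma$ pieces.

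\emph{Step 2: each block is usually small.} Fix a block $\mf{b}$ with parameters $L,a$. For a tile $Q$ of generation $a$ with $\av{W}_Q>0$, let $k_Q$ be the least integer with $2^{-3k_Q}\leq\vep^{-1}\av{W}_Q$. Give an atom of $\mf{b}$ with $P\subset Q$ the rank $h=0$ if $k=a$, and the rank $h=k-k_Q+1$ otherwise. In the second case $h\geq1$ by \eqref{range}. Let $\mf{b}_h$ be the set of atoms of rank $h$.

Within $\mf{b}_h$ the tile $Q$ determines $k$. So Lemma \ref{manyclass} applies to $F_{\mf{b}_h}$ at generation $a$. Denote by $m_{\mf{b},h}$ the quantity $m$ of that lemma, so that $m_{\mf{b},h}\leq m(\mf{b}_h)$. If $h\geq1$ then $k>a$, and by \eqref{class} the contribution of $Q$ to $m_{\mf{b},h}$ is at most
$$2^{-3k}\mu(Q)\leq8^{1-h}\vep^{-1}\int_QW\,d\mu .$$
Summing over the at most $2^\sigma$ blocks of range $L$, we obtain for every $h\geq0$
$$\sum_{\mf{b}}m_{\mf{b},h}\leq\min(1,8^{1-h}2^{(C_0+1)\sigma})m_* .$$
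Apply Lemma \ref{manyclass} to each $F_{\mf{b}_h}$ with $\alpha=\frac12(1+h)^{-2}\sigma^{-4}\beta^{-2}$. It follows that
\begin{equation}\label{blocksmall}
T_{\max}F_{\mf{b}}\leq\sigma^{-4}\beta^{-2}\quad\text{for every block }\mf{b}
\end{equation}
outside a set of measure
$$\lsm\sigma(\sigma^4\beta^2)^{23}\sum_{h\geq0}(1+h)^{46}\min(1,8^{1-h}2^{(C_0+1)\sigma})m_*\lsm(\beta\sigma)^{140}m_* .$$

\emph{Step 3: each piece is concentrated on a small set.} Fix a piece $\mf{p}$ with parameters $L,j$. By $(c)$ its tiles are distinct. Let $V_{\mf{p}}=2^{-j}\sum_P\pi_P^{-2}$, summed over these tiles, and let $j'=\fl{j}_{2L}>j-2L$.

For the atoms of $\mf{p}$, condition \eqref{range} fails with $2L$ in place of $L$. So if $Q$ has generation $j'$, then $W>\vep^{-1}\av{W}_Q$ on the tiles of $\mf{p}$ inside $Q$. These tiles therefore occupy at most a fraction $\vep$ of $Q$. The total measure of the tiles of $\mf{p}$ is at most $2^{3(j+\ell)}m(\mf{p})$. By Lemma \ref{count}$(b)$,
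$$|\{V_{\mf{p}}>C\vep\}|\lsm\vep^{-5/2}2^{-j'}2^{3(j+\ell)}m(\mf{p})\leq4^{q(\mf{p})}m(\mf{p}),\qquad q(\mf{p}):=j+3L+2C_0\sigma .$$
Let $\Omega_{\mf{p}}$ be the union of the cells contained in this set. Then
\begin{equation}\label{omega}
|\Omega_{\mf{p}}|\lsm4^{q(\mf{p})}m(\mf{p}),
\end{equation}
and $V_{\mf{p}}\lsm\vep$ off $\Omega_{\mf{p}}$.

Now apply the second estimate of Lemma \ref{manyclass} to $F_{\mf{p}}$, with $\alpha=8^{-\sigma}\beta^{-2}$. We choose $C_0\geq69/c$, so that $\vep^c\alpha^{-23}\leq\beta^{46}$. Then, outside a set of measure $\lsm\beta^{46}m_*$,
\begin{equation}\label{piecesmall}
T_{\max}F_{\mf{p}}(X)\leq8^{-\sigma}\beta^{-2}\quad\text{for every piece }\mf{p}\text{ with }X\notin\Omega_{\mf{p}} .
\end{equation}

\emph{Step 4: only a few blocks matter at each point.} We now let $\ell$ and the window vary. Discard all the exceptional sets from Steps 2 and 3. Their total measure is bounded by a constant times the right side of \eqref{leveleq}.

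For an integer $q$, let $\Omega_q$ be the union of the $\Omega_{\mf{p}}$ with $q(\mf{p})=q$. Let $G_q$ be the sum of the $F_{\mf{b}}$ over all blocks with $L<\Lambda$ and $a\geq q$. Take a point $X$ that has not been discarded, and let $q$ be least with $X\in\Omega_q$. If there is no such $q$, put $q=\infty$ and $G_q=0$. The blocks making up $F-G_q$ are of three kinds. In the following sums, recall that $\sigma_\ell$ takes each positive integer value at most once, and that the sum of $\beta^{-2}$ over all windows is $O(1)$.
\begin{itemize}
\item Blocks with $L=\Lambda$. There is one for each $\ell$ and each window. By \eqref{blocksmall} they contribute $O(1)$ to $T_{\max}(F-G_q)(X)$.
\item Blocks with $L<\Lambda$ and $a+4L+2C_0\sigma\leq q$. All their pieces have $q(\mf{p})<q$, and so $X\notin\Omega_{\mf{p}}$. By \eqref{piecesmall} they contribute $\lsm\sum_\sigma\sigma2^\sigma8^{-\sigma}\lsm1$.
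\item Blocks with $L<\Lambda$ and $q-4L-2C_0\sigma<a<q$. Since $L$ divides $a$, there are $O(\sigma)$ of these for each pair $(\ell,L)$. By \eqref{blocksmall} they contribute $\lsm\sum_\sigma\sigma^2\sigma^{-4}\lsm1$.
\end{itemize}
By \eqref{tri}, if $\Br F(X)$ exceeds a large constant, then $q$ is finite and $\Br G_q(X)>1$. It remains to prove that
\begin{equation}\label{tail}
\sum_q\int_{\Omega_q}(\Br G_q)^4\lsm\sum_{k,\ell}m_{k,\ell}.
\end{equation}

\emph{Step 5: the large classes.} Put $m_k=\sum_\ell m_{k,\ell}$ and $v_q=4^{-q}|\Omega_q|$. The pieces are disjoint sets of atoms, so \eqref{omega} gives $\sum_qv_q\lsm\sum_km_k$.

Let $V_k=\sum_z\nu_n|F_k(z)|^2\pi_z^{-2}$. By $(a)$ and Lemma \ref{count}$(b)$ at generation $k-1$,
$$V_k\leq C2^{-k}+|R_k|,\qquad\nms{R_k}_{5/2}^{5/2}\lsm2^{-k}\nms{F_k}_5^5\leq2^{-k/2}m_k .$$
So for $k\geq q$ and any probability density $w$, H\"older's inequality gives
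$$\nms{V_k\ast w}_{L^2(\Omega_q)}\lsm2^{-k}|\Omega_q|^{1/2}+2^{-k/5}m_k^{2/5}|\Omega_q|^{1/10}\lsm2^{(q-k)/5}(v_q+m_k)^{1/2}.$$
We have $|G_q|^2\leq\sum_{k\geq q}|F_k|^2$. Hence Lemma \ref{local}$(a)$, \eqref{sqfn} and Cauchy--Schwarz give
$$\int_{\Omega_q}(\Br G_q)^4\lsm\Big(\sum_{k\geq q}\nms{V_k\ast w}_{L^2(\Omega_q)}\Big)^2\lsm\sum_{k\geq q}2^{(q-k)/5}(v_q+m_k).$$
Summing in $q$ proves \eqref{tail}.
\end{proof}

\section{The stopping time argument}\label{stopping}
\subsection{Summing over the amplitudes}
We keep the setting of Section \ref{level}.

\begin{prop}\label{model}
Let $11/2\leq p\leq7$, and suppose that all leaves have depth at most $k_{\max}:=\fl{\log_2N}+3$. Then $\nms{\Br F}_p\lsm\Delta_p(N)\nms{F}_p$ for every finitely supported $F$.
\end{prop}
\begin{proof}
Let $\Lambda$ be the least power of two with $\Lambda\geq\min(k_{\max}+1,1/|p-6|)$. Let $i_0=0$ if $p\leq6$, and $i_0=\fl{k_{\max}/\Lambda}$ if $p>6$. Either one window contains $[0,k_{\max}]$, or $\Lambda|p-6|\geq1$. In both cases
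\begin{equation}\label{geom}
2^{k(p-6)/2}\lsm N^{\max(0,p-6)/2}\,2^{-\beta_k/2}\qquad(0\leq k\leq k_{\max}).
\end{equation}

For a tile $P$ let $r(P):=\max_{Q\supset P}\av{|F|^5}_Q^{2/5}$. For $j\in\Z$ let $\mc{Q}_j$ be the family of maximal tiles with $r(Q)>2^j$. These satisfy
\begin{equation}\label{cz}
\mu(Q)\leq2^{-5j/2}\int_Q|F|^5\,d\mu .
\end{equation}
Since $p\geq11/2$, the dyadic maximal theorem in $L^{p/5}(\mu)$ gives
\begin{equation}\label{doob}
\sum_j2^{j(p-5)/2}\sum_{Q\in\mc{Q}_j}\int_Q|F|^5\,d\mu\lsm\int r(\{z\})^{(p-5)/2}|F(z)|^5\,d\mu(z)\lsm\nms{F}_p^p .
\end{equation}

Fix $u\in\Z$ and let $\lambda=2^{u/2}$. The \emph{stopping tiles} are the maximal tiles $P$ with $r(P)>2^{u-\gen P}$. There are finitely many. If $z=(n,y)$ lies in none of them, then $|F(z)|\leq\lambda\nu_n^{1/2}$. By \eqref{pi}, such points contribute $O(\lambda\sum_n\nu_n)=O(\lambda)$ to $T_{\max}F$ everywhere.

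Let $F_0$ be the restriction of $F$ to the stopping tiles of generation $0$. These belong to $\mc{Q}_u$, so by \eqref{Tbounds},
$$\lambda^p|\{T_{\max}F_0>\lambda\}|\lsm2^{u(p-5)/2}\sum_{Q\in\mc{Q}_u}\int_Q|F|^5\,d\mu .$$
The sum of this over $u$ is controlled by \eqref{doob}.

Now let $P$ be a stopping tile of generation $k\geq1$. It lies in a unique $Q\in\mc{Q}_{u-k}$. Let $\ell(k,Q)$ be the largest power of two not exceeding $\min(\Lambda,k-\gen Q+1)$. With $\ell=\ell(k,Q)$ we have $\fl{k}_\ell\geq\gen Q$. So the ancestor $P'$ of $P$ of generation $\fl{k}_\ell$ satisfies $P\subset P'\subset Q$.

Let $F_{k,\ell}$ be the restriction of $F/(2\lambda)$ to the stopping tiles with the given $k$ and $\ell$, and let $A_{k,\ell}$ be the union of the corresponding $P'$. We check the hypotheses of Proposition \ref{levelprop}. The parent of a stopping tile of generation $k$ has $r\leq2^{u-k+1}$, which gives $(a)$. Condition $(b)$ holds by construction. For $(c)$, suppose that the same $P'$ arises from $k$ and from $k'>k$. The first gives $r(P')>2^{u-k}$. Since $\gen P'\leq k\leq k'-1$, the second gives $r(P')\leq2^{u-k'+1}\leq2^{u-k}$. This is a contradiction.

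Put $j=u-k$. By \eqref{cz},
$$\lambda^pm_{k,\ell}\lsm2^{k(p-6)/2}\,2^{j(p-5)/2}\sum_{Q\in\mc{Q}_j:\ \ell(k,Q)=\ell}\int_Q|F|^5\,d\mu .$$
Apply Proposition \ref{levelprop} and \eqref{tri}, sum over $u$, and change variables from $(u,k)$ to $(j,k)$. By \eqref{doob},
$$\nms{\Br F}_p^p\lsm\nms{F}_p^p\Big(1+\sup_Q\sum_{k=\gen Q}^{k_{\max}}2^{k(p-6)/2}(\beta_k\sigma_{\ell(k,Q)})^{140}\Big).$$
For fixed $Q$ and $\ell$, each window contains at most $\ell$ values of $k$ with $\ell(k,Q)=\ell$. Moreover $\sum_\ell\ell\sigma_\ell^{140}\lsm\Lambda$. Summing over the windows by \eqref{geom}, we find that the factor in parentheses is $\lsm\Lambda N^{\max(0,p-6)/2}$. Finally $\Lambda\leq2/|p-6|$, so $\Lambda^{1/p}\sim\Lambda^{1/6}$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
First suppose that $11/2\leq p\leq7$ and that $f_n$ has spectrum in $\theta_n(1/20)$. By Corollary \ref{bilin} it is enough to bound $\mathbf{B}_p$. So let $\mc{S}=\mc{S}_1\cup\mc{S}_2$ be a union of two transverse runs, and let $\sum_n\nms{f_n}_p^2=1$.

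We choose the tree as in the alphabetic code of Gilbert and Moore \cite{gilbert}. Divide $[0,1)$ into consecutive segments of lengths $\frac12(\nms{f_n}_p^2+1/\#\mc{S})$, $n\in\mc{S}$. Each contains a dyadic segment of at least a quarter of its length. These dyadic segments and their ancestors form a tree. Contracting the nodes that have only one child gives a tree as in Section \ref{tiles}, with
$$\nu_n\geq\tfrac18\max(\nms{f_n}_p^2,1/N).$$

Let $\eta$ be as in the proof of \eqref{line}. Let $\psi$ be Schwartz, with spectrum in $[-\frac1{100},\frac1{100}]$ and $\sum_{y\in\Z}\psi(\cdot-y)=1$. For $s\in\Z$ and $z=(n,y)$ put
$$f_z^s(x,t):=f_n(x,t+s)\eta(t)\psi(x+\gamma'(n)t-y),\qquad F^s(z):=\nu_n^{-1/2}\sup\pi_z^4|f_z^s| .$$
The spectrum of $f_z^s$ lies in $\theta_n$. Hence $f_z^s=\nu_n^{1/2}F^s(z)\varphi_z$ for a packet family depending on $s$. In the coordinates $(x+\gamma'(n)t,t)$ the spectrum of $f_n$ lies in a unit square. So in these coordinates $|f_n|^p\lsm|f_n|^p\ast(1+|\cdot|^2)^{-2}$, and therefore
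$$\nu_n^{p/2}F^s(z)^p\lsm\int|f_n(x,t+s)|^p\pi_z(x,t)^{-2}\,dx\,dt .$$
Summing in $y$, $s$ and $n$ gives $\sum_s\nms{F^s}_p^p\lsm\sum_n\nu_n^{1-p/2}\nms{f_n}_p^p\lsm1$. By Proposition \ref{model}, applied to finite truncations of $F^s$, and Fatou's lemma,
$$\int_{\R\times[s,s+1]}\min(|f_{\mc{S}_1}|,|f_{\mc{S}_2}|)^p\lsm\Delta_p(N)^p\nms{F^s}_p^p .$$
Summing in $s$ proves \eqref{dec} in this case.

For the same caps, decoupling holds with constant $1$ at $p=2$ and with constant $N^{1/2}$ at $p=\infty$. Take a smooth $\chi$ equal to $1$ on $[-\frac1{50},\frac1{50}]^2$ and supported in $[-\frac1{40},\frac1{40}]^2$. The multipliers
$$\chi_n(\zeta)=\chi\big(\zeta_1-n,\ \zeta_2-\gamma(n)-\gamma'(n)(\zeta_1-n)\big)$$
equal $1$ on $\theta_n(1/100)$, are supported in $\theta_n(1/20)$, and have kernels of bounded $L^1$ norm. Interpolate the map $(h_n)\mapsto\sum_n\chi_n(D)h_n$ from $l^2(L^p)$ to $L^p$, between $p=2$ and $11/2$ and between $p=7$ and $\infty$. This proves \eqref{dec} for all $p\geq2$ and the caps $\theta_n(1/100)$.

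For the caps $\theta_n(10)$, split $\mc{S}$ into residue classes $r$ modulo $1000$. For each class, rescale to the curve $10^{-6}\gamma(1000\xi+r)$, whose second derivative again lies in $[1,3]$. This reduces us to the previous case. \qed

\subsection{The upper bound in Theorem \ref{main}}
Let $\eta_B$ be a Schwartz function with spectrum in $B(0,\delta^2)$ and $1_B\leq|\eta_B|\lsm w_B\leq w_B^{1/p}$. After the rescaling $\zeta\mapsto(N\zeta_1,N^2\zeta_2)$, the spectrum of $\eta_B\mc{E}_{[n\delta,(n+1)\delta]}h$ lies in $\theta_n(10)$ for the curve $\gamma(\xi)=\xi^2$. Theorem \ref{main2} therefore gives $D_p(\delta)\lsm\Delta_p(N)$. \qed

\appendix
\section{The lower bound}
We use Bourgain's major arc example \cite{b93} and keep track of $p$. Letting $h$ approximate one point mass shows that $D_p(\delta)\gtrsim1$, so we may take $N$ large. Fix a smooth $\omega\geq0$ supported in $(0,1)$ with $\int\omega=1$, and put
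$$U(x,t):=\sum_n\omega(n/N)e(nx+n^2t).$$
Let $h$ approximate the sum of the point masses $\omega(n/N)$ at $n/N$, and take $B=[0,N^2]^2$. By periodicity, $D_p(\delta)\gtrsim N^{-1/2}\nms{U}_{L^p([0,1]^2)}$.

Let $c$ be small, let $q\leq cN$ be odd, and let $1\leq a,b\leq q$ with $(a,q)=1$. For $|\alpha|\leq c/N$ and $|\beta|\leq c/N^2$, Poisson summation gives
$$U\Big(\frac bq+\alpha,\frac aq+\beta\Big)=\frac Nq\sum_{m\in\Z}\ \sum_{r=1}^qe\Big(\frac{ar^2+(b+m)r}q\Big)\int\omega(v)e\Big(N\alpha v+N^2\beta v^2-\frac{mNv}q\Big)dv .$$
Each Gauss sum has modulus $q^{1/2}$. The integral has modulus at least $1/2$ for $m=0$, and is $O(c^2/m^2)$ for $m\neq0$. Hence $|U|\geq N/(4q^{1/2})$ on each of these boxes. The boxes are disjoint modulo $\Z^2$ and have area $\sim N^{-3}$. There are $\gtrsim8^i$ of them with $2^i\leq q<2^{i+1}$, provided that $2^{i+1}\leq cN$. Therefore
$$D_p(\delta)\gtrsim\Big(N^{p/2-3}\sum_{1\leq2^i\leq cN/2}2^{i(3-p/2)}\Big)^{1/p}.$$
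Put $M=1+\min(\log N,1/|p-6|)$. In this geometric sum, $\gtrsim M$ terms are within a factor $2$ of the largest. So $D_p(\delta)\gtrsim M^{1/p}N^{\max(0,\frac12-\frac3p)}$. Since $|\frac1p-\frac16|\log M\leq\frac1{12}$, we conclude that $D_p(\delta)\gtrsim\Delta_p(N)$. \qed

\end{document}
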